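# Orlov's conjecture for Chow motives of hyperkähler varieties with an isotropic divisor class

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ and $Y$ be smooth projective complex varieties of dimension $d$. By a theorem of Orlov, an equivalence $\Phi\colon D^b(X)\to D^b(Y)$ is the Fourier–Mukai transform of a kernel $P\in D^b(X\times Y)$. The Mukai vector $v(P)=\operatorname{ch}(P)\sqrt{\operatorname{td}}$ is then an invertible correspondence with rational coefficients. It has components in many codimensions, whereas a morphism of motives is a cycle of codimension exactly $d$. Orlov predicted that an invertible cycle of this codimension exists as well.

**Conjecture 1.1** (Orlov [Or]). *Derived equivalent smooth projective varieties have isomorphic rational Chow motives.*

For varieties with a holomorphic symplectic form, the following is known.

1. The conjecture holds for abelian varieties, since derived equivalent abelian varieties are isogenous. It holds for K3 surfaces by Huybrechts [H3], and for birational hyperkähler varieties by Rieß [Ri].
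2. Taelman [Ta] proved that derived equivalent hyperkähler varieties have isomorphic rational Hodge structures. Leijnse [Le] extended this to Enriques manifolds, and to holomorphic symplectic varieties under a condition on the LLV algebra.
3. Maulik, Shen and Yin [MSY2] obtained an isomorphism of homological motives for varieties of $K3^{[n]}$-type. Abuaf [Ab] obtained one for all holomorphic symplectic varieties.

The two papers in (3) reach Chow motives only conditionally. The first assumes Franchetta properties for powers of K3 surfaces. The second assumes that homologically trivial correspondences are nilpotent.

### Main results

We prove Conjecture 1.1 unconditionally for a large class of hyperkähler varieties, with no restriction on the dimension or the deformation type. A divisor class is called *isotropic* if its Beauville–Bogomolov–Fujiki square is zero.

**Theorem 1.2.** *Let $X$ be a hyperkähler variety, let $Y$ be a smooth projective variety, and let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence with kernel $P$. Assume that $\operatorname{NS}(X)$ contains a nonzero isotropic class, or that $P$ has rank zero. Then $X$ and $Y$ have isomorphic rational Chow motives.*

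The isomorphism is explicit. It is the codimension $d$ part of a composition of $v(P)$, its inverse, and exponentials of rational divisor classes.

An indefinite rational quadratic form in at least five variables represents zero. The pullback of an ample class under a Lagrangian fibration is isotropic. This gives:

**Corollary 1.3.** *Let $X$ be a hyperkähler variety which has Picard rank at least $5$ or admits a Lagrangian fibration. Then every Fourier–Mukai partner $Y$ of $X$ has the same rational Chow motive as $X$. In particular $\operatorname{CH}^i(X)_{\mathbb Q}\cong \operatorname{CH}^i(Y)_{\mathbb Q}$ for all $i$.*

In Section 6 we extend the theorem to all ground fields of characteristic $0$, and we prove Conjecture 1.1 for Enriques manifolds with $b_2\ge5$. We do not settle the conjecture for all hyperkähler varieties; the case that remains is described in Section 7.

We now outline the proof. Call a formal deformation of $X$ *gerby* if, to first order, it leaves $X$ unchanged and twists sheaves by a nonzero class in $H^2(X,\mathcal O_X)$. A coherent sheaf on $X\times Y$ which survives gerby deformations of both factors has isotropic support, hence dimension at most $d$. So a correspondence which survives them has no component of codimension less than $d$. If the same holds for its inverse, its codimension $d$ part is an isomorphism of motives.

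The kernel $P$ usually does not survive, since $\Phi$ turns a gerby deformation into a noncommutative one. An isotropic class provides a detour
$$
\text{gerby deformation of }X\ \longrightarrow\ \mathcal X\ \longrightarrow\ \mathcal Y\ \longleftarrow\ \text{gerby deformation of }Y .
$$
Here $\mathcal X$ and $\mathcal Y$ are ordinary formal deformations in the direction of the isotropic class, and the arrows come from equivalences built out of $\Phi$ and line bundles. The twists at the two middle terms match only after tensoring with fractional powers of line bundles. As all the deformations are commutative, we can apply Adams operations to the kernels, and these clear the denominators.

Several ingredients have predecessors. Orlov [Or] observed that a kernel supported in dimension $d$ gives an isomorphism of motives. Maulik, Shen and Yin [MSY1] combine Adams operations with support estimates in their work on compactified Jacobians. Huybrechts [H2], building on [HMS], controls the action of equivalences on Chow groups of K3 surfaces by specializing from a non-algebraic formal deformation. The exchange of gerbes with deformations of a fibration goes back to Donagi and Pantev [DP]. Our argument uses no fibration, and takes its support estimate from the gerbe.

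## 2. Preliminaries

Chow groups have rational coefficients. Hyperkähler varieties are projective, of dimension $d=2n$. A Fourier–Mukai partner of such a variety is again hyperkähler of the same dimension [HNW, Theorem 0.4].

### 2.1. Correspondences

For $\gamma\in \operatorname{CH}^\bullet(X\times Y)$, let $\gamma_j$ be its component in $\operatorname{CH}^{d+j}$. For an integer $k\geq1$ put
$$\gamma^{(k)}=\sum_j k^j\gamma_j .$$
The degrees $j$ add under composition, so $(\gamma'\circ\gamma)^{(k)}=\gamma'^{(k)}\circ\gamma^{(k)}$. We call $\gamma$ *nonnegative* if $\gamma_j=0$ for all $j<0$.

For $B\in\operatorname{NS}(X)_{\mathbb Q}$, we write $e^B$ for the correspondence $\Delta_*\exp(B)$. Note that $(e^B)^{(k)}=e^{kB}$.

**Lemma 2.1.** *If $\gamma$ is invertible and both $\gamma$ and $\gamma^{-1}$ are nonnegative, then $\gamma_0$ is an isomorphism of Chow motives.*

*Proof.* Take the degree $0$ parts of $\gamma^{-1}\circ\gamma=\Delta_X$ and $\gamma\circ\gamma^{-1}=\Delta_Y$. ∎

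### 2.2. The Mukai lattice

The Mukai lattice of a hyperkähler variety $X$ is
$$\widetilde H(X)=\mathbb Q\alpha\oplus H^2(X;\mathbb Q)\oplus\mathbb Q\beta .$$
It carries the Beauville–Bogomolov–Fujiki form on $H^2$. The classes $\alpha$ and $\beta$ are isotropic, orthogonal to $H^2$ and of type $(1,1)$, and $(\alpha,\beta)=-1$.

Let $x\wedge y\in\mathfrak{so}(\widetilde H(X))$ be the map $z\mapsto (y,z)x-(x,z)y$. We also write $e^B$ for $\exp(\beta\wedge B)$, so that for $u\in H^2$
$$e^B\alpha=\alpha+B+\tfrac12(B,B)\beta,\qquad e^Bu=u+(B,u)\beta,\qquad e^B\beta=\beta .$$

Fix a symplectic form $\sigma$. The space
$$HT^2(X)=H^2(\mathcal O_X)\oplus H^1(T_X)\oplus H^0(\textstyle\bigwedge^2T_X)$$
acts on $H^\bullet(X;\mathbb C)$ by contraction.

**Theorem 2.2** ([LL], [Ve], [Ta, Sections 2–4]).

1. *The Lie algebra $\mathfrak{so}(\widetilde H(X))$ acts faithfully on $H^\bullet(X;\mathbb Q)$, with $\beta\wedge u$ acting as cup product with $u\in H^2$.*
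2. *The subalgebra $SH(X)$ generated by $H^2$ embeds equivariantly in $\operatorname{Sym}^n\widetilde H(X)$, with $1\mapsto\alpha^n/n!$. The embedding respects gradings, Hodge structures and parallel transport. The class of a point maps to a nonzero multiple of $\beta^n$.*
3. *Every $\xi\in HT^2(X)$ acts as $\delta(\xi)\wedge\bar\sigma$ for a unique $\delta(\xi)\in\widetilde H^{1,1}(X)$. The map $\delta$ identifies the three summands of $HT^2(X)$ with $\mathbb C\beta$, $H^{1,1}(X)$ and $\mathbb C\alpha$.*
4. *An equivalence $\Phi$ induces a Hodge similitude $\varphi\colon\widetilde H(X)\to\widetilde H(Y)$, unique up to a scalar. The map $\Phi^H$ on cohomology is equivariant for $\operatorname{Ad}(\varphi)$, and on $SH(X)$ it is a multiple of $\operatorname{Sym}^n\varphi$.*

The formation of $\varphi$ respects composition, and tensoring with a line bundle $L$ gives $e^L$.

For $x\in X$ put $P_x=\Phi(\mathcal O_x)$, and let $c=\varphi(\beta)$. By the theorem, the cohomology class $v(P_x)$ is a nonzero multiple of $c^n$. As $c$ is a rational isotropic class of type $(1,1)$, the equivalence has one of three types.

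- **Type I:** $c\in\mathbb Q\beta$.
- **Type II:** $c=f+s\beta$ with $f\in\operatorname{NS}(Y)_{\mathbb Q}$ nonzero and isotropic.
- **Type III:** $c$ is a multiple of $e^B\alpha$ for some $B\in \operatorname{NS}(Y)_{\mathbb Q}$. Then $v(P_x)=\operatorname{rk}(P)\exp(B)$.

The kernel has nonzero rank exactly in type III. Since $\varphi$ is a similitude, $\Phi^{-1}$ has the same type as $\Phi$.

### 2.3. Twisted deformations

Let $Z$ be a hyperkähler variety or a product of two of them. Let $(A,\mathfrak m)$ be a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$.

A *twisted deformation* of $Z$ over $A$ is a pair $(\mathcal Z,b)$ of a flat deformation $\mathcal Z$ and a class $b\in H^2(\mathcal Z,\mathfrak m\mathcal O_{\mathcal Z})$. A *$b$-twisted* sheaf or complex is one twisted by the exponential of a cocycle representing $b$. Its special fibre is untwisted. Twists add under tensor products.

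Over a complete local ring, these notions refer to compatible systems over the Artinian quotients. The word *formal* means that the base is $R=\mathbb C[[t]]$. Formal deformations need not be algebraizable.

Twisted deformations are unobstructed, by the Bogomolov–Tian–Todorov theorem and the vanishing of $H^3(\mathcal O_Z)$. Their tangent space is
$$D(Z)=H^2(\mathcal O_Z)\oplus H^1(T_Z)\subset HT^2(Z).$$

For a line bundle $L$ on $Z$, there is a unique class $\operatorname{ob}(L)$ such that $L$ extends to an $\operatorname{ob}(L)$-twisted line bundle on $\mathcal Z$. It is the image of $L$ under the boundary map of
$$1\to1+\mathfrak m\mathcal O_{\mathcal Z}\to\mathcal O_{\mathcal Z}^\times\to\mathcal O_Z^\times\to1 .$$
We extend $\operatorname{ob}$ linearly to $\operatorname{NS}(Z)_{\mathbb Q}$.

A class in $H^{2p}(Z;\mathbb Q)$ *stays Hodge* on $\mathcal Z$ if its flat extension lies in $F^pH^{2p}_{\rm dR}(\mathcal Z/A)$.

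Let $Z$ be hyperkähler and let $f\in\operatorname{NS}(Z)_{\mathbb Q}$ be nonzero. Then $\operatorname{ob}(f)=0$ if and only if $f$ stays Hodge, if and only if $f$ is orthogonal to $F^2H^2_{\rm dR}(\mathcal Z/A)$. This condition defines a smooth hypersurface $\operatorname{Def}(Z,f)$ in the deformation space, whose tangent space is identified by $\delta$ with $f^\perp\subset H^{1,1}(Z)$ [H1, §1.14].

### 2.4. Obstructions

For $E\in D^b(Z)$, evaluation of natural transformations gives a map
$$\operatorname{ev}_E\colon HT^2(Z)\cong HH^2(Z)\to\operatorname{Ext}^2(E,E).$$
Here we use the Todd-corrected Hochschild–Kostant–Rosenberg isomorphism. It agrees with the uncorrected one on $D(Z)$, because $c_1(Z)=0$. Let
$$\tau_E\colon\operatorname{Ext}^2(E,E)\to\bigoplus_pH^{p+2}(\Omega_Z^p)$$
be the Buchweitz–Flenner semiregularity map multiplied by $\sqrt{\operatorname{td}}$.

Let $A'\to A$ be a surjection of local Artinian algebras whose kernel $J$ is killed by the maximal ideal. Let $(\mathcal Z',b')$ be a twisted deformation over $A'$. Let $\mathcal E$ be a twisted perfect complex on its restriction to $A$, with special fibre $E$. We use the following three results.

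**(O1)** There is a class $o(\mathcal E)\in\operatorname{Ext}^2(E,E)\otimes J$ which vanishes if and only if $\mathcal E$ extends over $A'$ ([Li], [Lo], [HT]). It is compatible with base change, with pullback, and with tensoring by twisted line bundles. Modifying $(\mathcal Z',b')$ by $\xi\in D(Z)\otimes J$ adds $\operatorname{ev}_E(\xi)$ to it.

For first order deformations the last statement is [To, Proposition 6.1]. The general case follows by base change along the difference map $A'\times_AA'\to\mathbb C\oplus J$. We choose the signs in the identification of the tangent space with $D(Z)$ so that it holds as written.

**(O2)** For all $\xi\in HT^2(Z)$ we have $\tau_E(\operatorname{ev}_E\xi)=\xi\cdot v(E)$ ([BF, §6.3] and [CRV, Theorem 1.4]).

**(O3)** If $b'=0$, then $\tau_E(o(\mathcal E))=0$ if and only if all components of $v(E)$ stay Hodge on $\mathcal Z'$. This is the main theorem of [Pr], combined with the degeneration of the Hodge–de Rham spectral sequence over $A'$ and the fact that the Todd class stays Hodge.

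**Definition 2.3.** Let $(\mathcal X,a)$ be a twisted formal deformation of a hyperkähler variety, with first order class $\xi\in D(X)$. Its *direction* is $\delta(\xi)\in H^{1,1}(X)\oplus\mathbb C\beta$. The deformation is *gerby* if its direction lies in $\mathbb C^\times\beta$.

We say that $E\in D^b(X\times Y)$ *lifts from $(\mathcal X,a)$ to $(\mathcal Y,b)$* if it is the special fibre of a $(b-a)$-twisted perfect complex on $\mathcal X\times_R\mathcal Y$.

**Lemma 2.4.**

1. *If $(\mathcal X,0)$ has direction $u$, then $(\mathcal X,\operatorname{ob}(B))$ has direction $e^Bu$.*
2. *Suppose the kernel $P$ of an equivalence lifts from $(\mathcal X,a)$ to $(\mathcal Y,b)$. Then $\varphi$ maps the direction of $(\mathcal X,a)$ to a nonzero scalar times the direction of $(\mathcal Y,b)$.*

*Proof.* For (1) we may assume that $B=c_1(L)$. Let $b_1$ be the first order term of $\operatorname{ob}(L)$. By (O1) and (O2) we have $(u\wedge\bar\sigma)(B)+b_1=0$. Thus $b_1=(u,B)\bar\sigma$, and the direction is $u+(u,B)\beta$.

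For (2), write the first order classes as $\xi_X=a_1+\kappa_X$ and $\xi_Y=b_1+\kappa_Y$. By (O1) and (O2),
$$(\kappa_X-a_1+\kappa_Y+b_1)\cdot v(P)=0.$$
For the Poincaré pairing, multiplication by $a_1$ is self-adjoint and the derivation $\kappa_X$ is skew-adjoint. So this equation says that $\Phi^H\circ\xi_X=\xi_Y\circ\Phi^H$. Hence $\operatorname{Ad}(\varphi)$ maps $\delta(\xi_X)\wedge\bar\sigma_X$ to $\delta(\xi_Y)\wedge\bar\sigma_Y$. The claim follows because $\varphi$ respects Hodge types. ∎

## 3. Liftable correspondences

In this section $(\mathcal X,a)$ and $(\mathcal Y,b)$ are twisted formal deformations of hyperkähler varieties $X$ and $Y$ of dimension $d$.

**Definition 3.1.** A correspondence $\gamma\in\operatorname{CH}^\bullet(X\times Y)$ is *liftable* from $(\mathcal X,a)$ to $(\mathcal Y,b)$ if the following holds for all sufficiently divisible $k$: the class $\gamma^{(k)}$ is a rational linear combination of Mukai vectors of complexes which lift from $(\mathcal X,ka)$ to $(\mathcal Y,kb)$.

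We call $\gamma$ a *link* if it is invertible, it is liftable, and $\gamma^{-1}$ is liftable in the opposite direction.

**Lemma 3.2.**

1. *If $E$ lifts from $(\mathcal X,a)$ to $(\mathcal Y,b)$, then $v(E)$ is liftable. If $E$ is moreover the kernel of an equivalence, then $v(E)$ is a link.*
2. *Compositions of liftable correspondences are liftable. Hence compositions and inverses of links are links.*
3. *For $B\in\operatorname{NS}(X)_{\mathbb Q}$, the correspondence $e^B$ is a link from $(\mathcal X,a)$ to $(\mathcal X,a+\operatorname{ob}(B))$.*
4. *If $\gamma$ is liftable from $(\mathcal X,0)$ to $(\mathcal Y,0)$, then every $\gamma_j$ stays Hodge on $\mathcal X\times_R\mathcal Y$.*

*Proof.* (1) Put $Z=X\times Y$, and let $\psi^k$ be the $k$-th Adams operation. It multiplies $\operatorname{ch}_i$ by $k^i$, so
$$v(E)^{(k)}=k^{-d}\,\operatorname{ch}(\psi^k[E])\cdot\theta_k\cdot\sqrt{\operatorname{td}},$$
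where $\theta_k$ is a rational polynomial in the classes $\operatorname{ch}_i(T_Z)$.

Each $\operatorname{ch}_i(T_Z)$ is a rational combination of the classes $\operatorname{ch}(\psi^l[T_Z])$. So $\theta_k$ is a rational combination of Chern characters of tensor products of bundles $\Omega^j_Z$ and their duals. These bundles lift without twist.

By Newton's formula, $\psi^k[E]$ is an integral combination of the classes of
$$\textstyle\bigwedge^{j_1}E\otimes\dots\otimes\bigwedge^{j_m}E,\qquad j_1+\dots+j_m=k .$$
Here $\bigwedge^jE$ is the summand of $E^{\otimes j}$ cut out by the antisymmetrizer. Applying the same construction to a lift of $E$ gives $k(b-a)$-twisted lifts of these complexes. So $v(E)$ is liftable.

If $E$ is the kernel of an equivalence, then the inverse kernel is the transpose of $E^\vee[d]$. It lifts in the opposite direction, by dualizing the lift of $E$.

(2) Convolve the lifted complexes. The twists on the middle factor cancel. Pushforward along a smooth proper morphism preserves perfect complexes and commutes with base change. By Grothendieck–Riemann–Roch, convolution corresponds to composition of Mukai vectors.

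(3) If $kB=c_1(L)$, then $(e^B)^{(k)}=v(\Delta_*L)$. The pushforward along the diagonal of the $k\operatorname{ob}(B)$-twisted extension of $L$ is the required lift. The same applies to $-B$.

(4) This follows from (O3), as the components of $\gamma^{(k)}$ are nonzero multiples of the $\gamma_j$. ∎

The next proposition is the step that gives vanishing modulo rational equivalence.

**Proposition 3.3.** *If $(\mathcal X,a)$ and $(\mathcal Y,b)$ are gerby, then every liftable correspondence between them is nonnegative. In particular, a link between them gives an isomorphism of the Chow motives of $X$ and $Y$.*

*Proof.* The deformations $(\mathcal X,ka)$ and $(\mathcal Y,kb)$ are also gerby. So it suffices to show that $v(E)$ is nonnegative when $E$ lifts from $(\mathcal X,a)$ to $(\mathcal Y,b)$.

Put $Z=X\times Y$, and view $\mathcal Z=\mathcal X\times_R\mathcal Y$ as a Noetherian formal scheme. On an affine open, a compatible system of perfect complexes comes from a perfect complex over the $t$-adically complete coordinate ring [St, Tag 0CQG]. So the derived limit $\mathcal E$ of the lifts of $E$ is a twisted perfect complex on $\mathcal Z$, and its cohomology sheaves $\mathcal H^i$ are coherent. Multiplication by $t$ gives exact sequences of coherent sheaves on $Z$
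$$0\to\mathcal H^i/t\to\mathcal H^i(E)\to\mathcal H^{i+1}[t]\to0,$$
where $[t]$ denotes the kernel of $t$.

Let $\mathcal T^i\subset\mathcal H^i$ be the $t$-power torsion. Put $\mathcal F^i=\mathcal H^i/\mathcal T^i$ and $F^i=\mathcal F^i/t$. The sheaf $\mathcal T^i$ is killed by a power of $t$, so dévissage gives $[\mathcal T^i/t]=[\mathcal T^i[t]]$ in $K_0(Z)$. Therefore
$$[E]=\sum_i(-1)^i\bigl([\mathcal H^i/t]-[\mathcal H^i[t]]\bigr)=\sum_i(-1)^i[F^i]\quad\text{in }K_0(Z).$$
It now suffices to show that each $F=F^i$ has support of dimension at most $d$, since then $v(F)$ has no component of codimension less than $d$.

The sheaf $\mathcal F^i$ is flat over $R$, so $F$ lifts to first order. The first order class of $(\mathcal Z,b-a)$ is $\bar\omega\in H^2(\mathcal O_Z)$, where $\omega=\lambda\sigma_X+\mu\sigma_Y$ with $\lambda,\mu\neq0$. In particular $\omega$ is a symplectic form on $Z$. By (O1) and (O2) we have $\bar\omega\cup v(F)=0$.

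Suppose that the support of $F$ has dimension $m>d$. The term of lowest degree in $v(F)$ is an effective cycle $\sum m_iW_i$ of dimension $m$, and it is killed by $\bar\omega$. For a Kähler form $h$ we obtain
$$\sum_i m_i\int_{W_i}\omega\wedge\bar\omega\wedge h^{m-2}=0 .$$
On the smooth locus of $W_i$ the integrand is nonnegative, and it vanishes only where the restriction of $\omega$ does. So the $W_i$ are isotropic for $\omega$. This is impossible, as $m>d=\frac12\dim Z$.

The last assertion follows from Lemma 2.1. ∎

## 4. Deforming the kernel

**Setup 4.1.** Let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence of hyperkähler varieties with kernel $P$, and let $c=\varphi(\beta)$. Fix $x\in X$, and define
$$\rho\colon\operatorname{Ext}^2(P,P)\longrightarrow\operatorname{Ext}^2(P_x,P_x)\xrightarrow{\ \tau_{P_x}\ }H^\bullet(Y;\mathbb C),$$
where the first map is restriction to $\{x\}\times Y$.

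Given a twisted deformation of $Y$, we want to find one of $X$ along which $P$ lifts. The following lemma says that $\rho$ detects the only obstruction.

**Lemma 4.2.** *The map $\rho$ has rank one, and its kernel is $\operatorname{ev}_P(D(X))$.*

*Proof.* As $\Phi$ is an equivalence, $\operatorname{Ext}^2(P,P)\cong HH^2(X)$ has dimension $\dim D(X)+1$.

For $\xi=a_1+\kappa\in D(X)$, the class $\tau_P(\operatorname{ev}_P\xi)=\xi\cdot v(P)$ induces the map $\Phi^H\circ(a_1-\kappa)$ on cohomology. This map is nonzero when $\xi\ne0$. So $\operatorname{ev}_P(D(X))$ is a hyperplane.

A twisted deformation of $X$ has a section through $x$, and the twist is trivial on that section. Restricting to it, we see from (O1) that $\operatorname{ev}_P(\xi)$ restricts to the obstruction for $P_x$ along the trivial deformation of $Y$. That obstruction is zero, so $\rho$ vanishes on the hyperplane.

It remains to show that $\rho\ne0$. For $\eta\in HT^2(Y)$, (O2) gives $\rho(\operatorname{ev}_P\eta)=\eta\cdot v(P_x)$. Up to a nonzero constant this is
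$$(\delta(\eta)\wedge\bar\sigma)\,c^n=-n\,(\delta(\eta),c)\,\bar\sigma c^{n-1}.$$
By Theorem 2.2(3) we can choose $\eta$ with $(\delta(\eta),c)\neq0$. ∎

### 4.1. Kernels of rank zero

**Proposition 4.3.** *Assume that $c=f+s\beta$, where $f$ may be zero. Let $(\mathcal Y,b)$ be a twisted formal deformation with $\operatorname{ob}(f)=0$. Then there is a twisted formal deformation $(\mathcal X,a)$ such that $P$ lifts from $(\mathcal X,a)$ to $(\mathcal Y,b)$.*

The semiregularity theorem (O3) concerns untwisted complexes. We reduce to that case by observing that the twist can be removed along infinitely many hypersurfaces in the universal base.

*Proof.* Let $S^\circ$ be the formal completion of $\operatorname{Def}(Y,f)$, or of the whole deformation space if $f=0$. Let $\mathcal Y^u$ be the universal family over $S^\circ$, and let $\theta$ generate the free module $H^2(\mathcal Y^u,\mathcal O)$, which has rank one.

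Put $\mathcal O_S=\mathcal O_{S^\circ}[[z]]$, with maximal ideal $\mathfrak m$. The given deformation is a pullback of $(\mathcal Y^u,z\theta)$. So it suffices to construct $(\mathcal X,a)$ and the lift of $P$ over $S$.

Let $H$ be an ample line bundle on $Y$, and write $\operatorname{ob}(H)=g\theta$ with $g\in\mathcal O_{S^\circ}$. The linear form $(H,-)$ is nonzero on $f^\perp\subset H^{1,1}(Y)$, since $H$ is not a multiple of $f$. By Lemma 2.4(1), $g$ therefore has a nonzero linear term. Hence the smooth hypersurfaces
$$S_k=\{z=kg\}\subset S,\qquad k\in\mathbb Z,$$
have pairwise distinct tangent hyperplanes. On $S_k$ the twist equals $\operatorname{ob}(H^k)$.

Suppose that $(\mathcal X,a)$ and a lift $\mathcal P$ have been constructed modulo $\mathfrak m^m$. Extend $(\mathcal X,a)$ arbitrarily to $\mathcal O_S/\mathfrak m^{m+1}$, and let
$$o\in\operatorname{Ext}^2(P,P)\otimes\mathfrak m^m/\mathfrak m^{m+1}$$
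be the obstruction to extending $\mathcal P$. Then $\rho(o)$ is a vector-valued homogeneous polynomial of degree $m$ on the tangent space of $S$.

Restrict $\mathcal P$ to $S_k$ and to a section of $\mathcal X$ through $x$. Then tensor with the twisted extension of $H^{-k}$. The result is an untwisted lift of $P_x\otimes H^{-k}$, whose obstruction class is the restriction of $o$. Its Mukai vector is a multiple of
$$(e^{-kH}c)^n=(f+s'\beta)^n$$
for some $s'\in\mathbb Q$.

By Theorem 2.2(2), the components of this class are Hodge at every point of $\operatorname{Def}(Y,f)$. That space is smooth, so they stay Hodge over all of its infinitesimal neighbourhoods of the origin. By (O3), the polynomial $\exp(-kH)\cup\rho(o)$ vanishes on the tangent hyperplane of $S_k$.

So $\rho(o)$ vanishes on infinitely many hyperplanes, and $\rho(o)=0$. By Lemma 4.2 and (O1), we can now modify the extension of $(\mathcal X,a)$ so that $o=0$. This completes the induction. ∎

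### 4.2. Kernels of nonzero rank

**Definition 4.4.** Let $f\in\operatorname{NS}(Y)_{\mathbb Q}$ be nonzero and isotropic. An *$f$-deformation* of $Y$ is an untwisted formal deformation with $\operatorname{ob}(f)=0$ and with direction in $\mathbb C^\times f$.

Such deformations exist, because $\operatorname{Def}(Y,f)$ is smooth and its tangent space $f^\perp$ contains $f$.

Now let $\Phi$ be of type III. Define rational divisor classes $B_X$ and $B_Y$ by
$$\varphi(\beta)\in\mathbb Q\,e^{B_Y}\alpha,\qquad\varphi^{-1}(\beta)\in\mathbb Q\,e^{B_X}\alpha,$$
and put
$$w=e^{-B_Y}\circ v(P)\circ e^{B_X},\qquad\widetilde\varphi=e^{-B_Y}\circ\varphi\circ e^{B_X}.$$
The similitude $\widetilde\varphi$ interchanges the lines spanned by $\alpha$ and $\beta$. It therefore restricts to a Hodge similitude $H^2(X;\mathbb Q)\to H^2(Y;\mathbb Q)$.

On $SH(X)$, the correspondence $w$ acts as a multiple of $\operatorname{Sym}^n\widetilde\varphi$. So it sends $u\in H^2(X)$ to a multiple of $\beta^{n-1}\widetilde\varphi(u)$, which lies in $H^{4n-2}(Y)$. Consequently there is a constant $\lambda\neq0$ with
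$$\int_Y w(u)\cup u'=\lambda\,(\widetilde\varphi(u),u')\qquad\text{for all }u\in H^2(X),\ u'\in H^2(Y).\tag{4.1}$$

**Proposition 4.5.** *Let $f_X\in\operatorname{NS}(X)_{\mathbb Q}$ be nonzero and isotropic, and let $f_Y$ be a nonzero rational multiple of $\widetilde\varphi(f_X)$. For every $f_Y$-deformation $\mathcal Y$, there is an $f_X$-deformation $\mathcal X$ such that $w$ is a link from $(\mathcal X,0)$ to $(\mathcal Y,0)$.*

*Proof.* Since $P_x$ has nonzero rank, $\rho(\operatorname{ev}_P\bar\sigma_Y)=\bar\sigma_Y\cup v(P_x)$ is nonzero. By Lemma 4.2,
$$\operatorname{Ext}^2(P,P)=\operatorname{ev}_P(D(X))\oplus\operatorname{ev}_P(H^2(\mathcal O_Y)).$$
By (O1) we can therefore choose, order by order, a twisted deformation $(\mathcal X,a)$ and a twist $b$ on $\mathcal Y$ such that $P$ lifts to some $\mathcal P$.

Restrict $\mathcal P$ to a section of $\mathcal X$ and take the determinant. This gives a $\operatorname{rk}(P)\,b$-twisted extension of $\det P_x$. As $c_1(P_x)=\operatorname{rk}(P)B_Y$, we find $b=\operatorname{ob}(B_Y)$. The same argument for the inverse kernel gives $a=\operatorname{ob}(B_X)$. By Lemma 3.2, $w$ is a link from $(\mathcal X,0)$ to $(\mathcal Y,0)$.

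By Lemma 2.4, $\widetilde\varphi$ maps the direction of $(\mathcal X,0)$ to a nonzero multiple of $f_Y$. So this direction lies in $\mathbb C^\times f_X$.

It remains to show that $\operatorname{ob}(f_X)=0$. Let $\sigma_{\mathcal X}$ generate $F^2H^2_{\rm dR}(\mathcal X/R)$. The map $H^2(X)\to H^{4n-2}(Y)$ induced by $w$ comes from the component $w_{2n-2}$, which stays Hodge by Lemma 3.2(4). Hence
$$w(\sigma_{\mathcal X})\in F^{2n}H^{4n-2}_{\rm dR}(\mathcal Y/R).$$
Since $f_Y$ stays Hodge, $w(\sigma_{\mathcal X})\cup f_Y$ lies in $F^{2n+1}H^{4n}_{\rm dR}=0$. By (4.1) this means that $(\sigma_{\mathcal X},f_X)=0$. ∎

## 5. Proof of Theorem 1.2

The remaining step is to link an $f$-deformation to a gerby one. An equivalence of type II does this.

**Lemma 5.1.** *Let $W$ and $Y$ be hyperkähler varieties, let $\mathcal Y$ be an $f$-deformation of $Y$, and let $H$ be an ample class on $Y$. Let $Q$ be the kernel of an equivalence $D^b(W)\to D^b(Y)$ whose similitude maps $\beta$ into $\mathbb Q^\times f+\mathbb Q\beta$. Then there are a gerby deformation $(\mathcal W,a)$ of $W$ and a class $B\in\mathbb QH$ such that $e^{-B}\circ v(Q)$ is a link from $(\mathcal W,a)$ to $(\mathcal Y,0)$.*

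*Proof.* Scale the similitude so that it maps $\beta$ to $c=f+s\beta$. By the Hodge index theorem $(H,f)\neq0$, so we can choose $B\in\mathbb QH$ with $(B,f)=s$. By Lemma 2.4(1), the direction of $(\mathcal Y,\operatorname{ob}(B))$ is a nonzero multiple of $e^Bf=c$.

Proposition 4.3 gives a deformation $(\mathcal W,a)$ such that $Q$ lifts from $(\mathcal W,a)$ to $(\mathcal Y,\operatorname{ob}(B))$. It is gerby by Lemma 2.4(2). Now apply Lemma 3.2. ∎

*Proof of Theorem 1.2.* By Proposition 3.3, it suffices to construct a link $\gamma$ from a gerby deformation of $X$ to a gerby deformation of $Y$. Write $v=v(P)$, and fix ample line bundles $H_X$ and $H_Y$. We treat the three types in turn.

**Type I.** Let $(\mathcal Y,b)$ be the trivial deformation of $Y$ with the twist $b=t\bar\sigma$. By Proposition 4.3, $P$ lifts from some $(\mathcal X,a)$ to $(\mathcal Y,b)$. Since $\varphi(\beta)\in\mathbb Q\beta$, Lemma 2.4(2) shows that $(\mathcal X,a)$ is gerby. We take $\gamma=v$.

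**Type II.** Write $c=f+s\beta$, and choose an $f$-deformation $\mathcal Y$. Lemma 5.1, applied to $\Phi$, gives a link $e^{-B_1}\circ v$ from a gerby deformation of $X$ to $(\mathcal Y,0)$.

The inverse of $\Phi$ also has type II, so $\varphi^{-1}(\beta)=f'+s'\beta$ with $f'$ nonzero and isotropic. The autoequivalence $\Phi\circ(H_X\otimes-)\circ\Phi^{-1}$ of $D^b(Y)$ has similitude $\varphi e^{H_X}\varphi^{-1}$, and
$$\varphi e^{H_X}\varphi^{-1}(\beta)=\beta+(H_X,f')\,c .$$
As $(H_X,f')\neq0$, Lemma 5.1 applies to this autoequivalence too. It gives a link from a gerby deformation of $Y$ to $(\mathcal Y,0)$. We take
$$\gamma=\bigl(e^{-B_2}\circ v\circ e^{H_X}\circ v^{-1}\bigr)^{-1}\circ\bigl(e^{-B_1}\circ v\bigr).$$

**Type III.** Here $P$ has nonzero rank, so by assumption there is a line bundle $f_X$ on $X$ with nonzero isotropic class. Let $f_Y$ be a line bundle whose class is a nonzero multiple of $\widetilde\varphi(f_X)$. Choose an $f_Y$-deformation $\mathcal Y$. Proposition 4.5 gives an $f_X$-deformation $\mathcal X$ and the link $w$ from $(\mathcal X,0)$ to $(\mathcal Y,0)$.

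Consider the autoequivalence $\Phi^{-1}\circ(f_Y\otimes-)\circ\Phi$ of $D^b(X)$. Its similitude is
$$e^{B_X}\,\widetilde\varphi^{-1}e^{f_Y}\widetilde\varphi\,e^{-B_X}.$$
We have $\widetilde\varphi(\beta)\in\mathbb Q^\times\alpha$, and $e^{f_Y}\alpha=\alpha+f_Y$ because $f_Y$ is isotropic. So for some $r\in\mathbb Q^\times$ this similitude maps $\beta$ to
$$e^{B_X}(\beta+rf_X)=rf_X+\bigl(1+r(B_X,f_X)\bigr)\beta .$$
Lemma 5.1 therefore links a gerby deformation of $X$ to $(\mathcal X,0)$. By symmetry, the autoequivalence $\Phi\circ(f_X\otimes-)\circ\Phi^{-1}$ links a gerby deformation of $Y$ to $(\mathcal Y,0)$. We take
$$\gamma=\bigl(e^{-B_2}\circ v\circ e^{f_X}\circ v^{-1}\bigr)^{-1}\circ w\circ\bigl(e^{-B_1}\circ v^{-1}\circ e^{f_Y}\circ v\bigr).$$

In each case $\gamma$ and $\gamma^{-1}$ are nonnegative, and $\gamma_0$ is the required isomorphism. ∎

## 6. Generalizations of the main theorem

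The deformations serve only to prove that $\gamma$ and $\gamma^{-1}$ are nonnegative. The formula for $\gamma$ involves just $v^{\pm1}$ and the following divisor classes:

- rational multiples of $H_X$ and $H_Y$;
- in type III, the classes $B_X$ and $B_Y$, which up to sign are the two components of $c_1(P)/\operatorname{rk}(P)$;
- in type III, the classes $f_X$ and $f_Y$. By (4.1), the line spanned by $f_Y$ has a generator determined by $w$, $f_X$ and intersection numbers.

So any symmetry of $X$ and $Y$ which preserves $v$, $H_X$, $H_Y$ and $f_X$ also preserves $\gamma$. We give two applications.

### 6.1. Other ground fields

**Theorem 6.1.** *Let $K$ be a field of characteristic $0$, and let $X$ be a hyperkähler variety over $K$. Let $Y$ be a smooth projective variety over $K$, with a $K$-linear equivalence $D^b(X)\simeq D^b(Y)$. Assume that the kernel has rank zero, or that $X$ carries a line bundle with nonzero isotropic class. Then $X$ and $Y$ have isomorphic rational Chow motives over $K$.*

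*Proof.* All the data descend to a finitely generated field, so we may assume that $K\subset\mathbb C$. Construct $\gamma$ over $\mathbb C$, using ample line bundles and an isotropic line bundle which are defined over $K$.

The divisor classes in the formula for $\gamma$ are invariant under $\operatorname{Aut}(\mathbb C/K)$. Since the Picard groups are discrete, these classes are defined over $K$ with rational coefficients. Hence so are $\gamma$ and $\gamma^{-1}$.

Rational Chow groups inject under extension of the ground field. So both correspondences are nonnegative over $K$, and Lemma 2.1 applies. ∎

### 6.2. Enriques manifolds

An *Enriques manifold* is a smooth projective variety $X$ which is not simply connected and whose universal cover $\widetilde X$ is hyperkähler. Its fundamental group $G$ is cyclic, $\widetilde X$ is its canonical cover, and $H^2(X,\mathcal O_X)=0$ [OS, Section 2].

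**Theorem 6.2.** *Let $X$ be an Enriques manifold such that $H^2(\widetilde X;\mathbb Q)^G$ contains a nonzero isotropic class. This holds, for example, if $b_2(X)\ge5$. Then every Fourier–Mukai partner $Y$ of $X$ has the same rational Chow motive as $X$.*

*Proof.* The space $H^2(\widetilde X;\mathbb Q)^G$ consists of divisor classes and has signature $(1,b_2(X)-1)$. This explains the example.

The canonical bundles of $X$ and $Y$ have the same order. By [BM, Theorem 4.5], the equivalence lifts to an equivalence between the canonical covers $\widetilde X$ and $\widetilde Y$, which is $G$-equivariant for a suitable identification of the deck groups. By the uniqueness of Fourier–Mukai kernels, the Mukai vector of its kernel is invariant under the diagonal action of $G$.

Construct $\gamma$ for this lift, using invariant ample classes and an invariant isotropic class. Then $\gamma_0$ is a $G$-equivariant isomorphism between the motives of $\widetilde X$ and $\widetilde Y$. Its restriction to the $G$-invariant summands is an isomorphism between the motives of $X$ and $Y$. ∎

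## 7. Epilogue

For complex hyperkähler varieties, Theorem 1.2 leaves one case of Conjecture 1.1 open. In that case the kernel has nonzero rank and $\operatorname{NS}(X)$ is anisotropic, which forces Picard rank at most $4$. The very general polarized variety has an anisotropic Néron–Severi group.

The method stops there because no equivalence of type II exists. Any equivalence which moves the point class then sends a gerby deformation to a noncommutative one, where the tensor powers needed in Lemma 3.2 are not available. We also do not know whether our isomorphism can be made compatible with the intersection product, as Fu and Vial [FV, Conjecture 4.7] predict.

## References

- **[Ab]** R. Abuaf, *Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties*, arXiv:2611.11708.
- **[BM]** T. Bridgeland, A. Maciocia, *Fourier–Mukai transforms for quotient varieties*, J. Geom. Phys. 122 (2017).
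- **[BF]** R.-O. Buchweitz, H. Flenner, *The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah–Chern character*, Adv. Math. 217 (2008).
- **[CRV]** D. Calaque, C. Rossi, M. Van den Bergh, *Căldăraru's conjecture and Tsygan's formality*, Ann. of Math. 176 (2012).
- **[DP]** R. Donagi, T. Pantev, *Torus fibrations, gerbes, and duality*, Mem. Amer. Math. Soc. 193 (2008).
- **[FV]** L. Fu, C. Vial, *A motivic global Torelli theorem for isogenous K3 surfaces*, Adv. Math. 383 (2021).
- **[H1]** D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999).
- **[H2]** D. Huybrechts, *Chow groups of K3 surfaces and spherical objects*, J. Eur. Math. Soc. 12 (2010).
- **[H3]** D. Huybrechts, *Motives of derived equivalent K3 surfaces*, Abh. Math. Semin. Univ. Hambg. 88 (2018).
- **[HMS]** D. Huybrechts, E. Macrì, P. Stellari, *Derived equivalences of K3 surfaces and orientation*, Duke Math. J. 149 (2009).
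- **[HNW]** D. Huybrechts, M. Nieper-Wisskirchen, *Remarks on derived equivalences of Ricci-flat manifolds*, Math. Z. 267 (2011).
- **[HT]** D. Huybrechts, R. Thomas, *Deformation-obstruction theory for complexes via Atiyah and Kodaira–Spencer classes*, Math. Ann. 346 (2010).
- **[Le]** D. Leijnse, *Varieties admitting a holomorphic symplectic form: LLV algebras and derived equivalences*, arXiv:2605.26398.
- **[Li]** M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).
- **[LL]** E. Looijenga, V. Lunts, *A Lie algebra attached to a projective variety*, Invent. Math. 129 (1997).
- **[Lo]** W. Lowen, *Obstruction theory for objects in abelian and derived categories*, Comm. Algebra 33 (2005).
- **[MSY1]** D. Maulik, J. Shen, Q. Yin, *Perverse filtrations and Fourier transforms*, Acta Math. 234 (2025).
- **[MSY2]** D. Maulik, J. Shen, Q. Yin, *On the Orlov conjecture for hyper-Kähler varieties via hyperholomorphic bundles*, arXiv:2601.20289.
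- **[OS]** K. Oguiso, S. Schröer, *Enriques manifolds*, J. Reine Angew. Math. 661 (2011).
- **[Or]** D. Orlov, *Derived categories of coherent sheaves, and motives*, Russian Math. Surveys 60 (2005).
- **[Pr]** J. P. Pridham, *Semiregularity as a consequence of Goodwillie's theorem*, Forum Math. Sigma 12 (2024), arXiv:1208.3111.
- **[Ri]** U. Rieß, *On the Chow ring of birational irreducible symplectic varieties*, Manuscripta Math. 145 (2014).
- **[St]** *The Stacks Project*.
- **[Ta]** L. Taelman, *Derived equivalences of hyperkähler varieties*, Geom. Topol. 27 (2023).
- **[To]** Y. Toda, *Deformations and Fourier–Mukai transforms*, J. Differential Geom. 81 (2009).
- **[Ve]** M. Verbitsky, *Cohomology of compact hyperkähler manifolds and its applications*, Geom. Funct. Anal. 6 (1996).
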